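\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{pr}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem*{lem*}{Lemma A}
\theoremstyle{remark}
\newtheorem*{re}{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\M{{\mathbb M}}\def\T{{\mathbb T}}
\def\Nc{{\mathcal N}}\def\Pc{{\mathcal P}}\def\Sc{{\mathcal S}}
\def\Bc{{\mathcal B}}\def\Wc{{\mathcal W}}\def\Lc{{\mathcal L}}
\def\dist{\operatorname{dist}}
\def\ip#1#2{\langle #1,#2\rangle}

\begin{document}

\title{$\ell^2$ Decoupling for Three-Dimensional Manifolds via Function-Dependent Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an $\ell^2$ decoupling inequality for every smooth hypersurface in $\R^4$, and for every smooth three-dimensional graph in $\R^n$, in the sharp range $2\le p\le 10/3$. Nothing is assumed about curvature. The pieces are flat simplices with logarithmic overlap, and they are selected according to the function being decoupled. Guth, Maldague, and Oh showed that no fixed selection can succeed in $\R^4$. As an application, we obtain a discrete restriction estimate for the integer points of an arbitrary algebraic hypersurface in $\R^4$.
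\end{abstract}

\section{Background}\label{s1}

Let $\M$ be the graph of a smooth map $\Phi:[-1,1]^k\to\R^{n-k}$, and let
$$\Nc_\delta(\M)=\{(\xi,\Phi(\xi)+v):\xi\in[-1,1]^k,\ |v|\le\delta\}.$$
We write $e(r)=e^{2\pi ir}$, and we denote the Fourier projection onto a set $S$ by
$$P_Sf(x)=\int_S\hat f(\xi)e(x\cdot\xi)\,d\xi.$$
The support of $\hat f$ will be called the \emph{spectrum} of $f$. A \emph{flat} set is a convex subset of $\Nc_{O(\delta)}(\M)$. The subject starts from the following result of \cite{BD1}.

\begin{te}\label{tBD}
Let $\M\subset\R^n$ be a hypersurface with definite second fundamental form, and let $2\le p\le\frac{2(n+1)}{n-1}$. Partition $\Nc_\delta(\M)$ into pieces $\tau$ lying over cubes of side $\delta^{1/2}$. If $f$ has spectrum in $\Nc_\delta(\M)$, then
\begin{equation}\label{l2}
\|f\|_p\lesssim_\epsilon\delta^{-\epsilon}\Big(\sum_\tau\|P_\tau f\|_p^2\Big)^{1/2}.
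\end{equation}
\end{te}

Bourgain, Demeter, and Kemp \cite{BDK} asked what survives for general $\M$ if the $\tau$ may be any flat sets. Two kinds of answer have appeared.

The first replaces \eqref{l2} by the weaker $\ell^p$ inequality. This was done in \cite{BD2} for nonzero Gaussian curvature. Kemp \cite{K} treated a class of surfaces whose curvature changes sign, with an $\ell^2$ sum over the positively curved part and an $\ell^p$ sum over the rest. Li and Yang then proved $\ell^p$ decoupling for all smooth hypersurfaces in $\R^3$ \cite{LY1} and in $\R^4$ \cite{LY2}.

The second keeps the $\ell^2$ sum, which is what discrete restriction estimates for arbitrary coefficients require. Guth, Maldague, and Oh \cite{GMO} proved \eqref{l2} for every smooth surface in $\R^3$ and $2\le p\le4$, using a fixed family of flat boxes with $O(\delta^{-\epsilon})$ overlap. They also showed that their theorem has no analogue for hyperbolic paraboloids in $\R^n$, $n\ge4$ \cite[Appendix B]{GMO}. The reason is that a point of the Lorentzian paraboloid in $\R^4$ lies on a circle of null lines. It therefore belongs to polynomially many maximal flat boxes, and different functions need different ones.

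\section{The main result}

We show that this is the only difficulty in $\R^4$. Every function can be decoupled, provided that it is allowed to choose its own flat sets. Simplices are open and of full dimension throughout.

\begin{te}\label{t1}
Let $2\le p\le10/3$, $\epsilon>0$, and $d\ge1$. There is $C=C(p,\epsilon,d)$ with the following property. Let $Q$ be a real polynomial on $\R^4$ of degree at most $d$ with coefficients bounded by $1$, and let $0<\delta<1/2$. Then there is a family $\Sc_\delta$ of at most $\delta^{-C}$ simplices, on each of which $|Q|\le C\delta$, such that the following holds.

For every $f\in L^2$ with spectrum in $\{\xi\in[-1,1]^4:|Q(\xi)|\le\delta\}$, there is a subfamily $\Pc(f)\subset\Sc_\delta$ satisfying
\begin{equation}\label{main}
\sum_{S\in\Pc(f)}1_S\le C\log\frac1\delta,\qquad
\|f\|_p\le C\delta^{-\epsilon}\Big(\sum_{S\in\Pc(f)}\|P_Sf\|_p^2\Big)^{1/2}.
\end{equation}
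The same is true if $f$ depends on additional variables, on which $P_S$ does not act.
\end{te}

\begin{te}\label{t2}
Let $\M\subset\R^n$, $n\ge4$, be the graph of a smooth map on $[-1,1]^3$, and let $2\le p\le10/3$ and $\epsilon>0$. For every $f\in L^2$ with spectrum in $\Nc_\delta(\M)$, there is a family $\Pc(f)$ of simplices contained in $\Nc_{C\delta}(\M)$, overlapping at most $C(\log\frac1\delta)^{n-3}$ times, for which the second inequality of \eqref{main} holds. The constant $C$ depends only on $\M$, $p$, and $\epsilon$.
\end{te}

In applications one bounds each $\|P_Sf\|_p$ by the $L^2$ mass of $\hat f$ on $S$. Only the overlap of $\Pc(f)$ matters then, and its dependence on $f$ costs nothing. Here is an example.

\begin{co}\label{c1}
Let $V\subset\R^4$ be the zero set of a nonzero real polynomial of degree at most $d$, and let $E\subset V\cap\Z^4\cap[-N,N]^4$. Let $\mu(E)$ be the largest number of points of $E$ on an affine subspace contained in $V$. For $2\le p\le10/3$,
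$$\Big\|\sum_{k\in E}a_ke(k\cdot x)\Big\|_{L^p(\T^4)}\lesssim_{d,p,\epsilon}N^\epsilon\mu(E)^{\frac12-\frac1p}\Big(\sum_{k\in E}|a_k|^2\Big)^{1/2}.$$
\end{co}

If $V$ contains no line, then $\mu(E)\le1$. In particular, the $L^{10/3}$ Strichartz estimate on $\T^3$ holds with $N^\epsilon$ loss for every integer polynomial dispersion relation whose graph contains no line. For line-free graphs in $\R^3$, compare \cite[Corollary 1.3]{GMO}. The factor $\mu(E)^{1/2-1/p}$ is attained when $E$ is a progression on a line of $V$. The elliptic paraboloid shows that $10/3$ cannot be increased in any of the three statements.

We do not know whether Theorem \ref{t1} holds in $\R^5$ and above. Nor do we settle the conjecture on decoupling line-free surfaces into squares, raised in \cite{K} and formulated in \cite[Conjecture 1.6]{GMO}.

The proof replaces $f$ by a measure $\sigma$ that dominates $\|P_Sf\|_p^2$ on flat sets, and then chooses the pieces according to $\sigma$. Section \ref{s5} shows that a loss can only come from cylinders inside the hypersurface. It uses the broad-narrow method of Bourgain and Guth \cite{BG} and the iteration of \cite{BD1,BD3}. Section \ref{s6} treats the cylinders and contains the main new argument. Cutting a cylinder across its rulings is lossy, but the loss is repaid when the cylinder carries little of $\sigma$. Cylinders that carry too much of $\sigma$ cannot overlap often, so these need not be cut.

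\section{Geometric preliminaries}

We use standard facts on semialgebraic sets \cite{BCR}. A \emph{Nash manifold} is a connected semialgebraic analytic submanifold of $\R^n$. It is a \emph{cylinder} if some vector $w\ne0$ is tangent to it everywhere. If a Nash manifold $Y$ is not a cylinder, then $\{\xi\in Y:v\in T_\xi Y\}$ has smaller dimension than $Y$ for each $v\neq0$.

\begin{lem}\label{lgeo}
Let $n\le4$, and let $Z\subset\R^n$ be a compact semialgebraic set of dimension $k<n$. There is a closed semialgebraic set $Z_1\subset Z$ of smaller dimension such that, in a small ball around any point of $Z\setminus Z_1$, the set $Z$ is a Nash manifold $M$ of one of two kinds.
\begin{enumerate}
\item[(a)] There are finitely many analytic maps $F_j$, each assigning to $\xi\in M$ a proper affine subspace through $\xi$. Within the ball, $F_j(\xi)$ lies in $M$ and $F_j$ is constant on it. Any open piece of an affine subspace that contains $\xi$ and lies in $M$ is contained in some $F_j(\xi)$.
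\item[(b)] $n=4$, and $M$ is an open piece of a quadric with nondegenerate indefinite second fundamental form.
\end{enumerate}
\end{lem}

\begin{proof}
We discard lower-dimensional sets as we go. Thus $Z$ agrees locally with its Zariski closure $V$ and is a Nash manifold $M$. Let $\Lc(\xi)\subset T_\xi M$ be the algebraic cone of directions of lines in $V$ through $\xi$. An algebraic cone in a plane is either the plane or a finite union of lines. So if $k\le2$, then $\Lc(\xi)$ contains finitely many maximal subspaces.

If $k=3$, then $\Lc(\xi)$ lies in the null cone of the second fundamental form, whose rank we may take to be locally constant. In rank $0$, $M$ is affine. In rank $1$ or $2$, the null cone lies in two planes, and there are again finitely many maximal subspaces. In rank $3$, either $\Lc(\xi)$ consists of finitely many lines, or the form is indefinite and $\Lc(\xi)$ is the whole null cone. If the latter occurs on an open set, Lemma A of the Appendix gives (b).

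In the remaining cases, the maximal affine subspaces of $V$ through $\xi$ depend semialgebraically on $\xi$ and are finite in number. Generically they form distinct analytic branches $F_j(\xi)$. If $\xi'\in F_j(\xi)$ is near $\xi$, then $F_j(\xi)\subset F_i(\xi')$ for some $i$. Continuity and maximality force $i=j$, so $F_j(\xi')=F_j(\xi)$.
\end{proof}

\section{Tools for acquiring $\Pc(f)$}

Fix $2\le p\le10/3$, $0<\epsilon<1$, and $n\le4$. From now on, $\|\cdot\|$ is the $L^p$ norm. Projections onto polytopes with boundedly many faces are uniformly bounded on $L^p$, and we use this without comment.

\subsection{Flat and cylindrical decoupling}
Suppose that $h_1,\dots,h_N$ have spectra in parallel slabs, lying over disjoint intervals of length at most $1$ with endpoints on a dyadic grid of step $\rho$. Then
\begin{equation}\label{flat}
\Big\|\sum h_i\Big\|\lesssim\log(1/\rho)\,N^{\frac12-\frac1p}\Big(\sum\|h_i\|^2\Big)^{1/2}.
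\end{equation}
For intervals of equal length, this follows by interpolating smooth projections between $p=2$ and $p=\infty$. In general, split each interval into dyadic ones, with at most two of each length.

We need Theorem \ref{tBD} only for plane curves. By Fubini's theorem and Minkowski's inequality, it extends to cylinders over such curves.

\subsection{Weight systems}
A \emph{cutoff} $\psi$ comes with an open parallelepiped $B_\psi$. It is a product of smooth compactly supported functions of the coordinates of $B_\psi$, each with values in $[0,1]$ and total variation at most $2$. Hence $\|\psi(D)G\|\lesssim\|P_{B_\psi}G\|$.

A \emph{reference measure} is a probability measure on $\R^n$ that dominates half of the standard Gaussian measure. The lower bound only serves to keep the weights below finite.

A \emph{weight system} is a countable family $\Psi$ of cutoffs together with numbers $c_\psi(\sigma)\ge0$, defined for every reference measure $\sigma$, such that
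\begin{equation}\label{cost}
\sup_\sigma c_\psi(\sigma)<\infty\ \text{ for each }\psi,\qquad
\sup_\sigma\sum_{\psi\in\Psi}c_\psi(\sigma)\big(|B_\psi|^\epsilon\sigma(B_\psi)\big)^{p/2}<\infty.
\end{equation}
For finite $\Psi'\subset\Psi$, define the seminorm
$$[G]_{\Psi'}=\Big(\sum_{\psi\in\Psi'}c_\psi(\sigma)\|\psi(D)G\|^p\Big)^{1/p}.$$
Uniformly in $\sigma$, we have $[G]_{\Psi'}\le C(\Psi')\|G\|$ and $[m(D)G]_{\Psi'}\le\|\check m\|_1[G]_{\Psi'}$.

A compact set $Z$ is \emph{controlled} by the system if the following holds for every $a>0$. There are a neighborhood $U$ of $Z$ and a finite $\Psi'\subset\Psi$, with $|B_\psi|\le a$ for all $\psi\in\Psi'$, such that
\begin{equation}\label{ctrl}
\|G\|\le a[G]_{\Psi'}
\end{equation}
for all $\sigma$ and all $G\in L^p$ with spectrum in $U$.

After raising \eqref{ctrl} to the power $p$, we may integrate it over additional variables. Countably many systems can be merged into one by multiplying their weights by small constants. Since $a$ is arbitrary, controlled sets remain controlled.

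Our systems all arise as follows. For each small dyadic $\rho$, we have a finite family $\Psi_\rho$ with $|B_\psi|\lesssim\rho$. For each $\sigma$, we have a subfamily $\Psi_\rho(\sigma)$ with
\begin{equation}\label{pack}
\sum_{\psi\in\Psi_\rho(\sigma)}\sigma(B_\psi)\lesssim\rho^{-\epsilon/8}.
\end{equation}
We set
\begin{equation}\label{weights}
c_\psi(\sigma)=\rho^{-\epsilon p/4}\sigma(B_\psi)^{1-p/2}\quad\text{for }\psi\in\Psi_\rho(\sigma),
\end{equation}
and $c_\psi(\sigma)=0$ otherwise. Then \eqref{cost} holds, and H\"older's inequality gives
\begin{equation}\label{holder}
\Big(\sum_{\psi\in\Psi_\rho(\sigma)}\|\psi(D)G\|^2\Big)^{1/2}\lesssim\rho^{\epsilon/8}[G]_{\Psi_\rho}.
\end{equation}

In the \emph{cube system}, $\Psi_\rho=\Psi_\rho(\sigma)$ has one cutoff for each dyadic $\rho$-cube in a bounded region. The cutoff equals $1$ on the cube and is supported in its double. This system controls finite sets, and we include it in every system.

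\subsection{Patching}

\begin{lem}\label{lpatch}
Let $Z_1\subset Z$ be compact, with $Z_1$ controlled or empty. If every point of $Z\setminus Z_1$ has a controlled compact neighborhood in $Z$, then $Z$ is controlled.
\end{lem}

\begin{proof}
Given $a$, take $U_1,\Psi_1$ for $Z_1$, and take $\chi\in C_c^\infty(U_1)$ equal to $1$ near $Z_1$. Near $Z$, write $1-\chi$ as a finite sum of test functions $\chi_i$, each of whose supports meets $Z$ inside a controlled set. Let $H=G-\chi(D)G$. Applying \eqref{ctrl} to each $\chi_i(D)G$ shows that $\|H\|\le a'[G]_{\Psi_2}$, with $a'$ as small as we please, once the spectrum of $G$ is close enough to $Z$. Then
$$\|G\|\le a[G-H]_{\Psi_1}+\|H\|\le a[G]_{\Psi_1}+(aC(\Psi_1)+1)a'[G]_{\Psi_2}.\qedhere$$
\end{proof}

\section{The role of transversality}\label{s5}

\begin{pr}\label{ptrans}
Let $n\ge2$, and let $Z$ be a compact subset of a smooth submanifold $Y\subset\R^n$. Suppose that $Z_v=\{\xi\in Z:v\in T_\xi Y\}$ is controlled for each unit vector $v$. Then $Z$ is controlled.
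\end{pr}

We first treat the transverse case. Let $w_\rho(x)=\rho^n(1+\rho|x|)^{-10n}$. Take points $\xi_1,\dots,\xi_n\in Z$ and unit normals $\nu_j$ to $Y$ at $\xi_j$, with $|\det(\nu_1,\dots,\nu_n)|\ge c^n$. Let $K$ be large in terms of $c$, and let $G_j=\chi_j(D)G$, where $\chi_j$ is a bump function at scale $1/K$ supported within $O(1/K)$ of $\xi_j$. For dyadic $\rho\le1/K$, set
$$A(\rho)=\Big\|\prod_{j=1}^n\Big(\sum_\tau|P_\tau G_j|^2*w_\rho\Big)^{\frac1{2n}}\Big\|,\qquad
D(\rho)=\Big(\sum_\tau\|P_\tau G\|^2\Big)^{1/2},$$
where $\tau$ runs over the dyadic cubes of side $\rho$.

\begin{lem}\label{linfl}
We have $A(\rho)\lesssim D(\rho)$. If $G$ has spectrum within $\rho^2$ of $Z$, then also $A(\rho)\lesssim_cA(\rho^2)^{1/2}D(\rho)^{1/2}$.
\end{lem}

\begin{proof}
The first claim follows from the inequalities of H\"older and Minkowski. The second is the ball inflation argument of \cite{BD3}, which we repeat in order to show that it needs no curvature.

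Let $\frac1q=\frac14+\frac1{2p}$. Then $2\le q\le p$, and $p/q\le4/3\le n/(n-1)$. Suppressing $j$, put
$$g_\tau=|P_\tau G_j|^q*w_\rho,\qquad m_\tau=|P_\tau G_j|^q*w_{\rho^2}.$$
The spectrum of $P_\tau G_j$ lies in an $O(\rho)\times\dots\times O(\rho)\times O(\rho^2)$ box whose short side is within $O(1/K)$ of the direction $\nu_j$. Let $T_\tau$ be the dual tube. Then $g_\tau\lesssim\mu_\tau*1_{T_\tau}/|T_\tau|$, where $\mu_\tau$ is the convolution of $g_\tau$ with a normalized, rapidly decaying weight adapted to $T_\tau$. On a ball $\Delta$ of radius $\rho^{-2}$, the function $m_\tau$ is essentially constant, and it bounds the average of $\mu_\tau$ over any fixed dilate of $\Delta$.

The multilinear Kakeya inequality \cite{G} states that $n$ families $\mathbb T_j$ of tubes of unit width, with uniformly transverse directions, satisfy
$$\int\prod_j\Big(\sum_{T\in\mathbb T_j}1_T\Big)^{\frac1{n-1}}\lesssim\prod_j(\#\mathbb T_j)^{\frac1{n-1}}.$$
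By rescaling, superposition, and Jensen's inequality, it gives, for $b_\tau\ge0$,
$$\frac1{|\Delta|}\int_\Delta\prod_j\Big(\sum_\tau b_\tau g_\tau\Big)^{\frac p{nq}}\lesssim\prod_j\Big(\sum_\tau b_\tau m_\tau\Big)^{\frac p{nq}}.$$
Take $b_\tau=m_\tau^{2/q-1}$, evaluated at the center of $\Delta$, and use
$$\sum g_\tau^{2/q}\le\Big(\sum m_\tau^{2/q}\Big)^{1-2/q}\Big(\sum m_\tau^{2/q-1}g_\tau\Big)^{2/q}.$$
Since $|P_\tau G_j|^2*w_\rho\lesssim g_\tau^{2/q}$, summing over $\Delta$ gives $A(\rho)\lesssim\|\prod_j(\sum_\tau m_\tau^{2/q})^{1/(2n)}\|$. Next,
$$\sum_\tau m_\tau^{2/q}\lesssim\Big(\sum_\tau|P_\tau G_j|^2*w_{\rho^2}\Big)^{1/2}\Big(\sum_\tau(|P_\tau G_j|^p*w_{\rho^2})^{2/p}\Big)^{1/2}.$$
By local $L^2$ orthogonality, we may replace the cubes in the first factor by cubes of side $\rho^2$. The inequalities of H\"older and Minkowski finish the proof.
\end{proof}

Let $\Psi'$ consist of the cube cutoffs at the scales $\rho_i=\rho^{2^i}$, $0\le i\le m$. By \eqref{holder}, $D(\rho_i)\lesssim\rho_i^{\epsilon/8}[G]_{\Psi'}$. If $G$ has spectrum within $\rho_m$ of $Z$, iteration yields
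\begin{equation}\label{multi}
A(\rho)\lesssim_{c,m}D(\rho_m)^{2^{-m}}\prod_{i<m}D(\rho_i)^{2^{-i-1}}\lesssim\rho^{\epsilon m/16}[G]_{\Psi'}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{ptrans}]
Fix $a<1$. By compactness of $Z$ and of the unit sphere, there are $c>0$ and a finite $\Psi_1$ such that, for every $v$, inequality \eqref{ctrl} holds with $\Psi_1$ on the $c$-neighborhood of
$$Z_v^c=\{\xi\in Z:\dist(v,T_\xi Y)\le c\}.$$

Take $K$ large, and write $G=\sum_\kappa G_\kappa$ using a smooth partition of unity adapted to cubes $\kappa$ of side $1/K$. For each nonzero term, choose $\xi_\kappa\in Z$ within $O(1/K)$ of $\kappa$. Let $\eta$ be a Schwartz function with $\|\eta\|=1$ and spectrum in the unit ball. Put $\eta_z(x)=K^{-n/p}\eta((x-z)/K)$, so that $\|G\|^p=\int\|\eta_zG\|^pdz$. Let $a_\kappa(z)=\|\eta_zG_\kappa\|$, and call $\kappa$ \emph{significant} at $z$ if $a_\kappa(z)\ge\lambda\max_{\kappa'}a_{\kappa'}(z)$. The constant $\lambda$ is chosen below.

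\emph{Narrow points.} Suppose that, for some $v$, all significant $\xi_\kappa$ lie in $Z_v^c$. Apply \eqref{ctrl} to the sum of the significant terms $\eta_zG_\kappa$, and then restore the others. This gives
$$\|\eta_zG\|\le a[\eta_zG]_{\Psi_1}+C(\Psi_1)K^n\lambda\max_\kappa a_\kappa(z).$$
The commutator of $\eta_z$ with $\psi(D)$, applied to $G$, has $L^p(dx\,dz)$ norm $O_\psi(\|G\|/K)$. So the $L^p(dz)$ norm of the right side is at most
$$a[G]_{\Psi_1}+C(\Psi_1)(K^{-1}+K^{2n}\lambda)\|G\|.$$
We fix $K$, and then $\lambda$, so that the last term is at most $\frac12\|G\|$.

\emph{Broad points.} At any other $z$, we select significant cubes $\kappa_j$ and unit normals $\nu_j$ at $\xi_{\kappa_j}$ one at a time. Given a unit vector $v$ orthogonal to $\nu_1,\dots,\nu_{j-1}$, some significant $\xi_{\kappa_j}$ lies outside $Z_v^c$, and so it has a unit normal with $\nu_j\cdot v>c$. Then $|\det(\nu_1,\dots,\nu_n)|\ge c^n$, and
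$$\|\eta_zG\|\lesssim_{K,\lambda}\prod_ja_{\kappa_j}(z)^{1/n}.$$
By the Bernstein and Cauchy--Schwarz inequalities,
$$a_\kappa(z)\lesssim_K\rho^{-n}\Big(\sum_\tau|P_\tau G_\kappa|^2*w_\rho(z)\Big)^{1/2}.$$
There are $O_K(1)$ possible tuples. By \eqref{multi}, the broad points contribute $O_{K,\lambda,m}(\rho^{\epsilon m/16-n})[G]_{\Psi'}$ to the $L^p(dz)$ norm. Choose $m>16n/\epsilon$, and then $\rho$ small, so that this is at most $a[G]_{\Psi'}$. Altogether $\|G\|\le4a[G]_{\Psi_1\cup\Psi'}$.
\end{proof}

\section{Decoupling for cylinders}\label{s6}

The following proposition asks for one system that serves infinitely many cylinders at once.

\begin{pr}\label{pcyl}
Let $M$ be as in Lemma \ref{lgeo}, and let $\xi_0\in M$. There are a closed ball $O$ centered at $\xi_0$ and a weight system with the following property. If $Y\subset M\cap O$ is a cylinder of dimension at most $2$, then every point of $Y$ has a controlled compact neighborhood in $Y$.
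\end{pr}

If $Y$ is not a piece of a line or plane, write it locally as $\{\Gamma(s)+tw\}$. Choose a linear map $\pi:\R^n\to\R^2$ with $\pi w=0$ for which $\pi\Gamma$ is not straight. Apart from finitely many $s$, the curve $\pi\Gamma$ is regular and has nonzero curvature. Near the other rulings, Theorem \ref{tBD} gives
\begin{equation}\label{rulings}
\|G\|\lesssim_Y\rho^{-\epsilon/16}\Big(\sum_I\|G_I\|^2\Big)^{1/2}
\end{equation}
whenever the spectrum of $G$ is within $\rho^2$ of $Y$. Here the $G_I$ are the projections onto parallel slabs containing the direction $w$, of any width $\sim_Y\rho$, and they cut $\Gamma$ into arcs of comparable length. By Lemma \ref{lpatch}, it suffices to control pieces of lines and planes, and curved cylinders away from finitely many rulings.

\subsection{Manifolds of kind (a)}
Choose $O$ so that the description in Lemma \ref{lgeo} holds on $20O$. For each $j$, take a maximal $\rho$-separated set of subspaces $F$ in $F_j(M\cap O)$. For each such $F$, take a cutoff equal to $1$ on the $C\rho$-neighborhood of $F\cap2O$, whose box lies within $O(\rho)$ of $F\cap10O$. These cutoffs form $\Psi_\rho=\Psi_\rho(\sigma)$. The map $F_j$ is Lipschitz and is constant on each $F$, so the boxes have bounded overlap and \eqref{pack} holds.

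If a piece of $Y$ lies in a single $F_j(\xi)$, then $G=\psi(D)G$ for one $\psi\in\Psi_\rho$ whenever the spectrum of $G$ is close enough to that piece. By \eqref{holder}, the piece is controlled. This covers lines and planes.

For a curved cylinder, analyticity provides one $j$ such that each ruling lies in $F_j(\Gamma(s))$. If $s\mapsto F_j(\Gamma(s))$ is constant, we are in the previous case. Otherwise it is an immersion apart from finitely many $s$, which we may avoid. Use \eqref{rulings} with slabs of width $c_Y\rho$, where $c_Y$ is small. The spectrum of each $G_I$ then lies in a set $\{\psi=1\}$ with $\psi\in\Psi_\rho$, and each $\psi$ is used $O_Y(1)$ times. Hence $\|G\|\lesssim_Y\rho^{\epsilon/16}[G]_{\Psi_\rho}$, as required.

\subsection{The Lorentzian quadric}
Now let $M=\{q=0\}$ be of kind (b). After a translation and dilation, $\xi_0=0$, the description (b) holds on the ball of radius $10$, and $O$ has radius $1/10$. Let $\ip\cdot\cdot$ be the bilinear form of the quadratic part of $q$. On $T_\xi M$ it is proportional to the second fundamental form. In particular, $M$ contains no piece of a plane.

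Split the directions of the lines of $M$ that meet $O$ into finitely many sets $\Wc$. We arrange that, on each $\Wc$, some coordinate $u$ satisfies $u(w)=1$, that $|w|\le2$, and that $\Wc$ lies in a dyadic unit cube. It suffices to build a system for one $\Wc$.

For $w\in\Wc$, let $\ell_w=\frac12\partial_wq$ and $\pi_w\xi=\xi-u(\xi)w$. We have $\ip ww=0$, and $\ell_w$ is an affine function with linear part $\ip w\cdot$, whose norm is $\sim1$. The line in direction $w$ through a point $\xi\in M$ lies in $M$ exactly when $\ell_w(\xi)=0$. Let $I_*=[-\frac12,\frac12)$; dyadic intervals are obtained by bisecting $I_*$. Put
\begin{align*}
\Gamma_w&=\{\xi\in M:u(\xi)=0,\ |\xi|\le1,\ \ell_w(\xi)=0\},\\
Y_w&=\{\xi:u(\xi)\in I_*,\ \dist(\pi_w\xi,\Gamma_w)\le\rho^2\}.
\end{align*}
A \emph{$w$-tube} is a nonempty set $\theta=Y_w\cap\pi_w^{-1}(\tau)$, where $\tau$ is a dyadic $\rho$-cube in $\{u=0\}$.

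Fix an integer $L\ge20/\epsilon$. We use only the scales $\rho=b^L$ with $b$ dyadic, and implicit constants may depend on $L$. For $0\le k\le L$, set
$$a_k=b^k,\qquad l_k=\rho/a_k.$$
A \emph{class of level $k$} is a nonempty intersection $\omega$ of $\Wc$ with a dyadic cube of side $a_k$. Choose $w_\omega\in\omega$. Tile $\{u=0\}$ by $\rho\times\rho\times\rho a_k$ rectangular boxes $R$ whose short side is along the gradient of $\ip{w_\omega}\cdot$. A \emph{box of class $\omega$} is a set
$$B=\{u\in I,\ \pi_{w_\omega}\xi\in R\},$$
where $I$ is dyadic of length $l_k$ and $R$ meets the ball of radius $C_k$. Here $C_0\gg C_1\gg\dots\gg C_L\gg1$ are constants. Writing $I^+=I+(-\rho,\rho)$, we define the enlargement and the \emph{core} of $B$ by
$$B^*=\{u\in I^+,\ \pi_{w_\omega}\xi\in C_kR\},\qquad B^\circ=\{u\in I,\ \pi_{w_\omega}\xi\in\tfrac12C_kR\}.$$
We say that $B$ is \emph{near} a set if $B^*$ meets it. Let $m(B)=\sigma(B^*)$. Then $m(B)\gtrsim\rho^4$, and the boxes of one class have total mass $O(1)$.

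\begin{lem}\label{lbox}
Let $\omega$ be a class of level $k$, and let $w\in\omega$.
\begin{enumerate}
\item Each box of class $\omega$ is near $O(1)$ $w$-tubes. If $k=L$, then each $w$-tube lies in the core of such a box.
\item Let $B$ be a box of class $\omega$ over $I$. Let $k'<k$, and let $I'\subset I$ be dyadic of length $l_{k'}$. There is a box $B[I']$ over $I'$, in the class of level $k'$ containing $\omega$, such that
$$B^*\cap\{u\in I'\}\subset B[I']^\circ,\qquad B^*\cap\{u\in I'^+\}\subset B[I']^*.$$
\item If $k<L$, $w'\in\omega$, and $|w-w'|>a_{k+1}$, then only $O(b^{-2})$ boxes of class $\omega$ are near both $Y_{w'}$ and a given $w$-tube.
\end{enumerate}
\end{lem}

\begin{proof}
For $w,w'\in\omega$, we have $\ip w{w'}=-\frac12\ip{w-w'}{w-w'}=O(a_k^2)$. Consider vectors of the form
$$sw+e,\qquad u(e)=0,\quad|s|\lesssim l_k,\quad|e|\lesssim\rho,\quad|\ip we|\lesssim\rho a_k.$$
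It follows that this description, up to constants, does not depend on the choice of $w\in\omega$. It applies to the differences of points of $B^*$, and to the differences of points of a $w$-tube lying over an interval of length $l_k$. This proves (1). Applied at level $k'$, it proves (2). It also shows that a $w$-tube is near $O(1)$ boxes over each interval, and that $\ell_{w'}$ varies by $O(\rho a_k)$ on $B^*$.

For (3), suppose that $B$ is near both $\theta$ and $Y_{w'}$. There is a point $\xi\in M$ within $\rho^2$ of $\theta\cap B^*$ with $\ell_w(\xi)=0$ and $|\ell_{w'}(\xi)|\lesssim\rho a_k$. Write $w'=w''+v$, where $w''\in T_\xi M$ and $v$ is $\ip\cdot\cdot$-orthogonal to $T_\xi M$. Then $|v|\lesssim\rho a_k$. The vector $w$ is null in the three-dimensional Lorentzian space $T_\xi M$, so
$$\dist(w'',\R w)^2\lesssim|\ip{w''}{w''}|+|\ip{w''}w|\lesssim\rho^2a_k^2+|\ip{w'}w|.$$
Since $\dist(w',\R w)\gtrsim a_{k+1}\gg\rho a_k$, we obtain $|\ip{w'}w|\gtrsim a_{k+1}^2$.

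The points $\xi$ obtained from two such boxes differ by $sw+e$, with $|e|\lesssim\rho$ and $\ip we=0$. Comparing the values of $\ell_{w'}$ gives $|s|a_{k+1}^2\lesssim\rho a_k$. That is, $|s|\lesssim b^{-2}l_k$.
\end{proof}

The next lemma gives each box a preferred direction, depending only on $\sigma$. Cutting out the boxes that prefer some other direction will turn out to be affordable.

\begin{lem}\label{lgreedy}
Let $\omega$ be a class of level $k<L$. Its boxes can be sorted into $O(\log^3\frac1\rho)$ types and assigned directions $w(B)\in\omega$ so that the following holds. Given a type and $w\in\omega$, let $E_\theta$ be the set of boxes of that type that are near the $w$-tube $\theta$ and satisfy $|w(B)-w|>a_{k+1}$. Then
\begin{equation}\label{balanced}
\sum_\theta\#E_\theta\sum_{B\in E_\theta}m(B)\lesssim b^{-4}\log\frac1\rho.
\end{equation}
\end{lem}

\begin{proof}
Fix a dyadic $m$, and consider the $O(1/m)$ boxes with $m\le m(B)<2m$. A \emph{bundle} with direction $w'\in\omega$ and length $h$ is a union $E$ of sets of boxes, one set for each of several $w'$-tubes. Each set consists of between $h$ and $2h$ boxes near its tube, and $h$ is dyadic. Call the bundle \emph{rich} if $hm\,\#E\ge1$.

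Remove rich bundles, one after another, until the remaining boxes contain none. A removed box receives the direction of its bundle and the type $(m,h,s)$, where $s\sim\#E$ is dyadic. The remaining boxes receive the type $m$ and arbitrary directions.

For the type $m$, the tubes with $\#E_\theta\sim h$ define a bundle that is not rich. By Lemma \ref{lbox}(1), they contribute $O(1)$ to \eqref{balanced}, and we sum over $h$.

There are $O(1/(ms))$ bundles of type $(m,h,s)$, and each uses $O(s/h)$ tubes. Apply Lemma \ref{lbox}(3) first to the tube $\theta$, and then to the tubes of the bundles. This gives
$$\#E_\theta\lesssim\frac{b^{-2}}{ms},\qquad\sum_\theta\#E_\theta\lesssim\frac{b^{-2}}{ms}\cdot\frac sh.$$
So the left side of \eqref{balanced} is $O(b^{-4}/(hms))=O(b^{-4})$, by richness.
\end{proof}

We include the level $k$ in the name of a type. Let $\Lambda\sim\log^3\frac1\rho$ bound the number of types.

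\medskip
\emph{Construction of the system.} Let $B$ be a box over $I$, of class $\omega$ and level $k$. A dyadic interval $I'\subset I$ of length $l_{k'}$, $k'<k$, is \emph{foreign} to $B$ if
$$\dist(w(B[I']),\omega)>a_{k'+1}.$$
Its type is that of $B[I']$. A dyadic interval $I_0\subset I$ of length $\rho$ is \emph{native} if it lies in no foreign interval. Set
$$\nu(B)=\sum_{I_0\text{ native}}\sigma(B^*\cap\{u\in I_0^+\}).$$
We claim that
\begin{equation}\label{native}
\sum_B\nu(B)\lesssim1,
\end{equation}
where the sum runs over all levels and all classes.

Indeed, suppose that a point $\xi$ is counted for the pair $(B,I_0)$. Let $B_k=B$, and for $k'<k$ let $B_{k'}=B[I']$, where $I'\supset I_0$ has length $l_{k'}$. Then $\xi\in B_{k'}^*$ for every $k'\le k$. None of these $I'$ is foreign, so $B_{k'}$ leaves $O(1)$ possibilities for the class of $B_{k'+1}$. Given that class, $\xi$ leaves $O(1)$ possibilities for $B_{k'+1}$ itself. There is only one class of level $0$. Hence $\xi$ is counted $O(1)$ times, which proves \eqref{native}.

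For each type $t$ that occurs among the foreign intervals of $B$, let $N_t(B)$ be the number of these intervals, and let $m_t(B)$ be the sum of their masses $m(B[I'])$. Call $t$ \emph{heavy} for $B$ if $m_t(B)\ge\nu(B)$. Remove from $I$ all foreign intervals of heavy type. We call the components $J$ of the remainder the \emph{gaps} of $B$.

For every interval $J\subset I$ with endpoints on the $\rho$-grid, choose a cutoff $\psi_{B,J}$ that equals $1$ on $B^\circ\cap\{u\in J\}$ and has box $B^*\cap\{u\in J^+\}$. These cutoffs form $\Psi_\rho$. Those for which $J$ is a gap of $B$ form $\Psi_\rho(\sigma)$.

Each $\rho$-interval in a gap is either native or contained in a foreign interval whose type is not heavy. By Lemma \ref{lbox}(2),
\begin{equation}\label{gaps}
\sum_{J\text{ a gap of }B}\sigma(B_{\psi_{B,J}})\lesssim\Lambda\nu(B).
\end{equation}
Together with \eqref{native}, this gives \eqref{pack}.

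\medskip
\emph{Decomposition of a tube.} Fix $w\in\Wc$. Given a $w$-tube $\theta$, start with a box $B_\theta$ of level $L$, in the class of $w$, whose core contains $\theta$. Split $I_*$ into the gaps of $B_\theta$ and the maximal removed intervals $I'$. Repeat the process in each $B_\theta[I']$. The level falls at each repetition, and nothing is removed at level $0$.

In this way, $I_*$ is partitioned into gaps $J$ of certain \emph{visited} boxes $B$, with $\psi_{B,J}=1$ on $\theta\cap\{u\in J\}$. All visited boxes are near $\theta$, and their classes contain $w$. Every visited box other than $B_\theta$ belongs to the set $E_\theta$ that Lemma \ref{lgreedy} associates with its type.

Sort the pairs $(B,J)$ into $O(\Lambda^2)$ groups according to two labels. The first is the type of $B$, with a separate label for $B=B_\theta$. The second is the heavy type $t$ of $B$ for which $N_t(B)$ is largest, with a separate label if there is no heavy type. In a fixed group, let $N_\theta$ be the number of pairs belonging to $\theta$, and let $M_\theta$ be the sum of their masses $\sigma(B_{\psi_{B,J}})$. We claim that
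\begin{equation}\label{key}
\sum_\theta N_\theta M_\theta\lesssim\Lambda^3b^{-4}.
\end{equation}

If there is no heavy type, then each $B$ has a single gap, of mass at most $m(B)$. In this case \eqref{key} follows from \eqref{balanced}, or from $\sum_\theta m(B_\theta)\lesssim1$.

Otherwise, by \eqref{gaps} and the heaviness of $t$,
$$N_\theta\lesssim\Lambda\sum_BN_t(B),\qquad M_\theta\lesssim\Lambda\sum_Bm_t(B),$$
where $B$ runs over the visited boxes of $\theta$ in the group. These boxes lie over disjoint intervals. Their foreign intervals of type $t$ therefore give distinct elements of the set $E_\theta$ for the type $t$. So \eqref{balanced} again gives \eqref{key}.

\medskip
\emph{Conclusion.} Let $Y$ be a cylinder with direction $w\in\Wc$, and let $G$ have spectrum sufficiently close to a small compact piece of $Y$. Then the spectrum lies in $Y_w$. Let $G_\theta$ be the projection onto the set $\pi_w^{-1}(\tau)$ that defines $\theta$. We have
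$$\|G\|\lesssim_Y\rho^{-\epsilon/16}\Big(\sum_\theta\|G_\theta\|^2\Big)^{1/2}.$$
If $Y$ is a segment, this holds because only $O(1)$ terms are nonzero. Away from the exceptional rulings of a curved $Y$, it follows from \eqref{rulings}, since each slab meets $O_Y(1)$ of the relevant tubes and conversely.

Split each $G_\theta$ along its gaps, and apply \eqref{flat} within each group. The piece over $J$ has norm $O(\|\psi_{B,J}(D)G\|)$. Write $\psi=\psi_{B,J}$. Within one group, H\"older's inequality gives
$$\sum_\theta N_\theta^{1-\frac2p}\sum_J\|\psi(D)G\|^2\le\Big(\sum_\theta N_\theta M_\theta\Big)^{1-\frac2p}\Big(\sum_{\theta,J}\sigma(B_\psi)^{1-\frac p2}\|\psi(D)G\|^p\Big)^{\frac2p}.$$
Each $\psi$ occurs for $O(1)$ tubes, and $\frac12-\frac1p\le\frac15$. By \eqref{key} and \eqref{weights},
$$\|G\|\lesssim_Y\Lambda^{O(1)}b^{-4/5}\rho^{\epsilon/4-\epsilon/16}[G]_{\Psi_\rho}\lesssim\rho^{\epsilon/10}[G]_{\Psi_\rho}.$$
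Taking $\rho$ small completes the proof of Proposition \ref{pcyl}.\qed

\section{Proof of Theorem \ref{t1}}

\begin{pr}\label{pall}
Let $n\le4$. Every compact semialgebraic set $Z\subset\R^n$ of dimension less than $n$ is controlled by some weight system.
\end{pr}

\begin{proof}
We induct on $n$ and on $\dim Z$; finite sets are controlled by cubes. In view of Lemmas \ref{lgeo} and \ref{lpatch}, and since countably many systems can be merged, it suffices to control $M\cap O$ for a small closed ball $O$ around a point of $M$.

Suppose that $M$ is a cylinder with direction $w$. The orthogonal projection of $M\cap O$ to $w^\perp$ is controlled, by induction on $n$. Reference measures project to reference measures. We pull the system back, multiplying each cutoff by a fixed cutoff in the direction $w$.

Suppose that $M$ is not a cylinder, and take the system of Proposition \ref{pcyl}. We show by induction on dimension that it controls every compact semialgebraic subset of $M\cap O$. Off a closed semialgebraic subset of smaller dimension, such a set is locally a Nash manifold $Y$. By Lemma \ref{lpatch}, we need only control small compact semialgebraic pieces of $Y$. If $Y$ is a cylinder, then $\dim Y<\dim M\le3$, and Proposition \ref{pcyl} applies. If it is not, then all the sets $Z_v$ have smaller dimension, and Proposition \ref{ptrans} applies.
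\end{proof}

The next statement is the form that we iterate. Let $|Q|_\infty$ denote the largest absolute value of a coefficient of $Q$.

\begin{pr}\label{pstep}
Given $1\le n\le4$, $d$, and $a>0$, there are $t>0$ and a finite family $\Bc$ of open parallelepipeds of volume at most $a$ with the following property. Let $Q\ne0$ have degree at most $d$. Let $G$, which may depend on additional variables, have spectrum in $\{|\xi|\le1,\ |Q|\le t|Q|_\infty\}$. If $\sigma$ is a finite measure with
$$\|P_BG\|^2\le|B|^\epsilon\sigma(B)\quad\text{for all }B\in\Bc,$$
then $\|G\|^2\le a\,\sigma(\R^n)$.
\end{pr}

\begin{proof}
By homogeneity, we may assume that $|Q|_\infty=1$ and that $\sigma$ is a probability measure. Average $\sigma$ with the Gaussian measure to obtain a reference measure. Given $Q_0$ with $|Q_0|_\infty=1$, apply Proposition \ref{pall} to its zero set in the closed unit ball. By \eqref{cost} and \eqref{ctrl}, the conclusion holds for all $Q$ near $Q_0$, with some $t$ and $\Bc$. The set of normalized polynomials is compact.
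\end{proof}

We now construct $\Sc_\delta$. For a convex body $S$, let $v(S)$ be the volume of its $\delta$-neighborhood, and let $v_0$ be the volume of a $\delta$-ball. We choose a small constant $a$, then a large constant $H$, and then a large constant $C_1$. Starting from a fixed simplex containing $[-1,1]^4$, we grow a tree of simplices. A simplex on which $|Q|\le C_1\delta$ is a leaf, and the leaves form $\Sc_\delta$.

Let $S$ be any other simplex of the tree. By John's theorem, it lies in an ellipsoid comparable to it, with semiaxes $\alpha_1\ge\dots\ge\alpha_4$. Thus $v(S)\sim\prod_i\max(\alpha_i,\delta)$. Use affine coordinates $\zeta$ in which the ellipsoid is the unit ball, and let $n$ be the number of $\alpha_i$ that are at least $H\delta$. On $S$,
$$Q=Q_0(\zeta_1,\dots,\zeta_n)+O(H\delta),\qquad|Q_0|_\infty\gtrsim C_1\delta.$$
If $n=0$, then $\bar S$ misses $\{|Q|\le\delta\}$, and we discard $S$. Otherwise, for $C_1$ large, the spectrum of $P_Sf$ lies in $\{|Q_0|\le t|Q_0|_\infty\}$.

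For each $B\in\Bc$, triangulate $S\cap(B\times\R^{4-n})$ into $O(1)$ simplices $S'$. These are the children of $S$. If $H$ is large in terms of $\Bc$, then
$$v(S')\le C_2|B|\,v(S),$$
with $C_2$ absolute. We take $a\le1/(2C_2)$. Then the tree has depth $O(\log\frac1\delta)$ and at most $\delta^{-C}$ vertices. It does not depend on $f$.

Suppose now that $\sigma$ is a finite measure satisfying
\begin{equation}\label{dom}
\|P_Sf\|^2\le\sigma(S)\quad\text{for all }S\in\Sc_\delta.
\end{equation}
We claim that every vertex satisfies $\|P_Sf\|^2\le(v(S)/v_0)^\epsilon\sigma(S)$. This is true for the leaves. If it is true for the children of $S$, then for each $B\in\Bc$,
$$\|P_{B\times\R^{4-n}}P_Sf\|^2\le C_3|B|^\epsilon(v(S)/v_0)^\epsilon\,\sigma\big(S\cap(B\times\R^{4-n})\big),$$
with $C_3$ absolute. Apply Proposition \ref{pstep} to the projection of $\sigma|_S$ to $\R^n$, treating the other variables as parameters. For $a\le1/C_3$, we obtain the claim for $S$. At the root, it says that
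\begin{equation}\label{root}
\|f\|^2\lesssim\delta^{-4\epsilon}\sigma(\R^4).
\end{equation}

It remains to extract $\Pc(f)$. The faces of the leaves cut $\R^4$ into at most $\delta^{-C}$ cells of all dimensions. By linear programming duality, the least mass $\sigma(\R^4)$ permitted by \eqref{dom} equals
$$X=\max\Big\{\sum_{S\in\Sc_\delta}y_S\|P_Sf\|^2:\ y_S\ge0,\ \sum_Sy_S1_S\le1\Big\}.$$
Take a maximizer, and select each $S$ independently with probability $y_S$. A given cell is covered $j$ or more times with probability at most $1/j!$. So for a suitable $j\sim\log\frac1\delta$, the overlap is less than $j$ outside an event of probability $1/(2\#\Sc_\delta)$.

The sum of $\|P_Sf\|^2$ over the selected simplices has expectation $X$, and it never exceeds $X\,\#\Sc_\delta$. Hence some selection has overlap less than $j$ and sum at least $X/2$. We take it as $\Pc(f)$. Now \eqref{root} gives \eqref{main}, after renaming $\epsilon$.\qed

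\begin{re}
Section \ref{s5} and the iteration above work in any dimension, for $p\le\frac{2(n+1)}{n-1}$. The restriction $n\le4$ enters through Lemma \ref{lgeo} and Section \ref{s6}. In $\R^5$, a point of a hypersurface can lie on a continuum of maximal planes, and a cylinder can have a two-dimensional base.
\end{re}

\section{Appendix}

\subsection{A characterization of quadrics}
The following is a form of the classical theorem of Maschke, Pick, and Berwald; see \cite{NS}.

\begin{lem*}
Let $\varphi$ be analytic on a ball in $\R^3$, with nondegenerate indefinite Hessian. If every null direction at every point is the direction of a segment in the graph of $\varphi$, then the graph lies in a quadric.
\end{lem*}

\begin{proof}
The cubic form $D^3\varphi$ vanishes on the null cone, so it is divisible by $D^2\varphi$. Thus $\varphi_{ijk}=\beta_i\varphi_{jk}+\beta_j\varphi_{ik}+\beta_k\varphi_{ij}$. Contracting with the inverse Hessian gives $5\beta=\nabla\log|\det D^2\varphi|$. With $\lambda=|\det D^2\varphi|^{-1/5}$, we therefore have
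\begin{equation}\label{cubic}
\lambda\varphi_{ijk}+\lambda_i\varphi_{jk}+\lambda_j\varphi_{ik}+\lambda_k\varphi_{ij}=0.
\end{equation}
Differentiate in the $l$-th variable, antisymmetrize in $k$ and $l$, and contract in $j$ and $k$. The result is $\lambda_{il}=\mu\varphi_{il}$ for a function $\mu$. Since $\mu_k\varphi_{il}$ is then symmetric, $\mu$ is constant. Hence $\lambda=\mu\varphi+A$ with $A$ affine. Now \eqref{cubic} says that all third derivatives of $\frac12\mu\varphi^2+A\varphi$ vanish.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
As in \cite{LY1}, partition $[-1,1]^3$ into cubes of side about $\delta^\epsilon$, at a cost of $\delta^{-O(\epsilon)}$. On each cube, the component $\Phi_j$ is within $O(\delta)$ of a Taylor polynomial $T_j$ of degree $\lceil1/\epsilon\rceil$.

After a harmless normalization, apply Theorem \ref{t1} to the polynomials $\xi_{3+j}-T_j(\xi_1,\xi_2,\xi_3)$, $1\le j\le n-3$, in succession. Each involves only four variables, and each application is made to the pieces produced by the previous one. The final pieces are convex polytopes in $\Nc_{C\delta}(\M)$, with boundedly many faces and overlap $O((\log\frac1\delta)^{n-3})$. Triangulate them.\qed

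\subsection{Proof of Corollary \ref{c1}}
We may assume that $N$ is large. The polynomials of degree at most $d$ that vanish on $E$ form the kernel of an integer matrix with $O_d(1)$ columns and entries at most $N^d$. By Cramer's rule, this kernel has a basis $Q_1,\dots,Q_r$ of integer polynomials with coefficients at most $N^{O_d(1)}$.

Let $\delta=N^{-A}$, with $A=A(d)$ large. For a fixed nonnegative bump function $\phi$ supported in the unit ball, define
$$\hat f(\xi)=\sum_{k\in E}a_k\,\phi\big((\xi-k/2N)/\delta\big).$$
Apply Theorem \ref{t1} in succession to suitable normalizations of $Q_i(2N\xi)$. We obtain an $\ell^2$ decoupling into convex sets $S$ with overlap $(\log N)^{O_d(1)}$.

Let $E_S$ be the set of $k\in E$ whose bumps meet $S$. On the convex hull of $E_S$, we have $|Q_i|\le CN^{O_d(1)}\delta<d^{-d}$. At a convex combination of points of $E_S$ whose coefficients have denominator $d$, the value of $Q_i$ lies in $d^{-d}\Z$, and so it is zero. These points determine a polynomial of degree at most $d$ on the affine span of $E_S$. Thus every $Q_i$ vanishes on this span. The span therefore lies in $V$, and $\#E_S\le\mu(E)$.

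By the inequalities of Hausdorff--Young and H\"older,
$$\|P_Sf\|_p\lesssim(\mu(E)\delta^4)^{\frac12-\frac1p}\|P_Sf\|_2.$$
Sum the squares, using the overlap bound. It remains to note that $\|f\|_2\sim\delta^2\|a\|_{\ell^2}$ and, by periodicity, $\|f\|_p\gtrsim\delta^{4-4/p}\|\sum a_ke(k\cdot x)\|_{L^p(\T^4)}$.\qed

\end{document}
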